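\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Fact}[Thm]{Fact}
\newtheorem*{Thm*}{Theorem}
\newtheorem*{Def}{Definition}
\newtheorem*{Rem}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\fr}{fr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\monster}{\mathcal U}
\newcommand{\mm}{\mathfrak m}
\newcommand{\OO}{\mathcal O}

\title{Two dichotomies for NIP fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an infinite NIP field $K$, with arbitrary extra structure, has a
definable V-topology if and only if no generically stable type on the projective
line is fixed by $\PGL_2(K)$. In particular, every infinite field definable in a
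distal structure has a definable V-topology. Furthermore, we prove that an NIP
field of characteristic $0$ is elementarily equivalent to a henselian field if
and only if it violates a weak form of Hilbert's irreducibility theorem for
Kummer covers.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about finding valuations on NIP fields. We ask which NIP fields
define a topology of valuation type, and which are henselian up to elementary
equivalence. We give a necessary and sufficient condition for the first property
in all characteristics, and for the second in characteristic $0$.

Jahnke and Simon \cite{JS20} determined when a henselian valued field is NIP,
under a finiteness hypothesis on $p$th powers, and Anscombe and Jahnke
\cite{AJ24} removed this hypothesis. Both papers start from a given henselian
valuation. They are expected to describe all NIP fields because of
\emph{Shelah's conjecture}, by which an infinite NIP field is separably closed,
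is real closed, or has a non-trivial henselian valuation. By \cite{HHJ20}, this
implies the \emph{henselianity conjecture}, by which every NIP valued field is
henselian. The main evidence is due to Johnson.

\begin{Fact}[{\cite{Joh20}}]
Both conjectures hold for fields of finite dp-rank. Every unstable field of finite
dp-rank has a definable V-topology.
\end{Fact}

Here a \emph{V-topology} is the topology of a non-trivial valuation or absolute
value. It is \emph{definable} if $0$ has a uniformly definable basis of
neighbourhoods. Without a bound on the rank, the following is known about
valuations that are already given.

\begin{Fact}[\cite{Joh21}, \cite{HHJ20}]\label{known}
Every NIP valued field of positive characteristic is henselian. If $(K,v_1,v_2)$
is NIP and $v_1$ is henselian, then $v_1$ and $v_2$ are comparable.
\end{Fact}

Krupi\'nski \cite{Kru15} and Dupont, Hasson and Kuhlmann \cite{DHK19} obtained
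definable valuations from multiplicative subgroups of finite index, under further
assumptions. For stable fields, Shelah's conjecture holds if the field is large
(\cite{JTWY24}), strongly stable (\cite{JY26}) or of positive characteristic
(\cite{CFTY26}).

Our first main result applies to every infinite NIP field. It says that such a
field either has a definable V-topology, or has a type that behaves like the
generic type of a stable field. It is part of Theorem \ref{main1} in section
\ref{sec3}.

\begin{Thm*}
Let $K$ be an infinite NIP field, possibly with extra structure. Then exactly one
of the following holds:
\begin{enumerate}
\item $K$ has a definable V-topology;
\item some generically stable global type on $\mathbb P^1$ is fixed by
$\PGL_2(K)$.
\end{enumerate}
The second case occurs if and only if $\SL_2(K)$ is definably amenable.
\end{Thm*}

Hence every infinite field definable in a distal structure has a definable
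V-topology. So does every infinite NIP field with a definable linear order, even
if the order is unrelated to the field operations.

The second main result identifies the obstruction to henselianity. It is
arithmetic, and it involves only Kummer theory. For a prime $\ell$, we call
elements of a field $L$ \emph{independent modulo $\ell$th powers} if they are
non-zero and their classes in the $\mathbb F_\ell$-vector space
$L^\times/(L^\times)^\ell$ are linearly independent.

\begin{Def}
Let $K$ be a field of characteristic $0$.
\begin{enumerate}
\item We call $K$ \emph{$\ell$-Hilbertian} if for all $n$ and all distinct
$a_1,\dots,a_n\in K$ there is $t\in K$ such that $t+a_1,\dots,t+a_n$ are
independent modulo $\ell$th powers.
\item We call $K$ \emph{virtually Kummer--Hilbertian} if there are a prime $\ell$
and an integer $d$ with the following property. For all $n$ and all distinct
$a_1,\dots,a_n\in K$, there are an extension $L/K$ of degree at most $d$ and
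$t\in L$ such that $t+a_1,\dots,t+a_n$ are independent modulo $\ell$th powers in
$L$.
\end{enumerate}
\end{Def}

Condition (1) is Hilbert's irreducibility theorem for the polynomials
$Y^\ell-\prod_i(X+a_i)^{e_i}$, with $0\le e_i<\ell$ not all zero. The next
statement is Theorem \ref{main2} in section \ref{sec4}.

\begin{Thm*}
Let $K$ be an NIP field of characteristic $0$. Then exactly one of the following
holds:
\begin{enumerate}
\item $K$ is elementarily equivalent, as a ring, to a field with a non-trivial
henselian valuation;
\item $K$ is virtually Kummer--Hilbertian.
\end{enumerate}
\end{Thm*}

Along the way we show that an NIP valued field $(K,v)$ is henselian as soon as,
for a single prime $\ell$, the group $L^\times/(L^\times)^\ell$ is finite for all
finite extensions $L/K$ (Theorem \ref{hens}). Thus the finiteness hypothesis used
in \cite{JS20}, once imposed on finite extensions, makes the assumption of
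henselianity redundant.

We do not settle Shelah's conjecture. In characteristic $0$, our results show that
it is equivalent to the assertion that $\ell$-Hilbertian fields have the
independence property (Corollary \ref{equiv}), and we do not know whether this is
true.

Both theorems rest on one construction. A definable family of equivalence
relations gives a closure operator on finite subsets of the field, which records
the translations that are invisible to the relations. This operator is a system of
ideals in the sense of Lorenzen \cite{Lor50}, and his version of Krull's theorem
on integral closure turns it into valuations; see \cite{CLN19} for a modern
account. NIP bounds the number of these valuations by the argument of Baldwin and
Saxl \cite{BS76}. We take two further ideas from Johnson's work on dp-finite
fields. One is to reach definable topologies through $\bigvee$-definable
intersections of finitely many valuation rings. The other is to exclude two
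independent valuations by comparing the roots of an element at both of them.

We carry out the construction in section \ref{sec2}. In section \ref{sec3} we show
that if it never yields a valuation, then it yields a generically stable type. In
section \ref{sec4} we apply it to multiplicative subgroups and deduce the results
on henselianity.

\section{From equivalence relations to valuations}\label{sec2}

By an NIP field we mean a field $K$ which is a sort of some NIP structure.
Definable sets may use parameters from the whole structure, and types over $K$,
saturation and elementary extensions also refer to the whole structure. Our
references for NIP and for valuations are \cite{Sim15} and \cite{EP05}.

In this section, $K$ is an infinite $\aleph_1$-saturated NIP field and
$k\subseteq K$ is a countably infinite subfield. We write $\langle F\rangle$ for
the $k$-linear span of $F\subseteq K$, and $x\cdot y=\sum_jx_jy_j$ for tuples of
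equal length. For $F,G\subseteq K$, the set of products is denoted by $FG$. If $V$
is a $k$-subspace of $K^n$, we call an $n$-type $p$ \emph{$V$-periodic} if $p+v=p$
for all $v\in V$.

The first lemma is close to an observation on invariant measures in
\cite[Section 4]{Kru15}.

\begin{Lem}\label{periodic}
For each $n$ there is a complete $k^n$-periodic $n$-type over $K$ which is
finitely satisfiable in $k^n$.
\end{Lem}

\begin{proof}
The group $G=k^n\rtimes k^\times$ is solvable, so there is a $G$-invariant
finitely additive probability measure $\mu$ on all subsets of $k^n$. Let
$X\subseteq K^n$ be definable, and let $\Omega$ be the $G$-orbit of $X\cap k^n$.
The members of $\Omega$ are traces of a uniformly definable family. By NIP,
$\Omega$ is therefore totally bounded for the pseudometric
$\mu(Y\mathbin{\triangle}Y')$ (see \cite[Section 7.1]{Sim15}). For $g\in G$, put
\[
\rho(g)=\sup_{Y\in\Omega}\mu(Y\mathbin{\triangle}gY).
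\]
This function is invariant under conjugation.

Fix $a\in k^n$ and $\varepsilon>0$, and let $Y_1,\dots,Y_r$ be an
$\varepsilon$-net in $\Omega$. As $k$ is infinite, there are $\lambda\ne\lambda'$
in $k$ such that $Y_i+\lambda a$ and $Y_i+\lambda'a$ are at distance at most
$2\varepsilon$ for all $i$. So the translation by $(\lambda-\lambda')a$ has
$\rho\le4\varepsilon$. It is conjugate to the translation by $a$, which thus has
$\rho=0$.

Hence the trace of $X\mathbin{\triangle}(X+a)$ on $k^n$ is null for all $X$ and
$a$. Any complete type containing all definable sets whose trace has measure $1$
is as required.
\end{proof}

\begin{Cor}\label{coset}
Let $V\subseteq K$ be a finite-dimensional $k$-subspace. A definable set
$Y\subseteq K$ contains a coset of $V$ if and only if it belongs to a complete
$V$-periodic type over $K$.
\end{Cor}

\begin{proof}
Let $f\in K^n$ span $V$, and let $p$ be as in Lemma \ref{periodic}. If
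$z+V\subseteq Y$, then the image of $p$ under $x\mapsto z+x\cdot f$ is
$V$-periodic and contains $Y$. The converse holds by saturation.
\end{proof}

The next lemma provides a finite set of points, most of which behave like
realizations of a periodic type over any given parameter. It is essential that the
points are chosen before the parameter.

\begin{Lem}\label{test}
Let $\phi(x,y;z)$ be a formula without parameters, where $x$ and $y$ are tuples of
field variables and $|x|=n$. There is $d$ such that for every $m$ there are
$t_1,\dots,t_m\in K^n$ with the following property. For every parameter $c$, all
but at most $d$ of the indices $i$ satisfy:
\begin{center}
for each $b\in k^{|y|}$, the truth value of $\phi(t_i+s,b;c)$ is the same for all
$s\in k^n$.
\end{center}
\end{Lem}

\begin{proof}
Choose $d$ such that the instances $\phi(x,y;c)$ shatter no $d+1$ pairs $(x,y)$.
By Lemma \ref{periodic} and saturation, there is a tuple $(t_1,\dots,t_m)$ whose
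type over $k$ is $k^{nm}$-periodic.

Suppose that for some $c$ the condition fails on a set $I$ of $d+1$ indices. For
$i\in I$, choose $b_i,s_i^0,s_i^1$ with entries in $k$ such that
$\phi(t_i+s_i^1,b_i;c)$ holds and $\phi(t_i+s_i^0,b_i;c)$ fails. For any
$\eta\colon I\to\{0,1\}$, the tuples $(t_i+s_i^{\eta(i)})_{i\in I}$ and
$(t_i)_{i\in I}$ have the same type over $k$. So there is $c_\eta$ such that
$\phi(t_i,b_i;c_\eta)$ holds exactly when $\eta(i)=1$. This contradicts the choice
of $d$.
\end{proof}

\begin{Def}
For a definable equivalence relation $\sim$ on $K$ and $h\in K$, let
\[
B_h(\sim)=\{z\in K: z+h\not\sim z\}.
\]
We call $\sim$ \emph{flat} (over $k$) if there is no $h$ for which $B_h(\sim)$
contains a coset of $kh$. A \emph{flat family} is a non-empty uniformly definable
family of flat equivalence relations which is invariant under the action of
$K^\times$ by multiplication.
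\end{Def}

A definable equivalence relation with finitely many classes is flat. Indeed, a
complete $kh$-periodic type over $K$ concentrates on one class, so it does not
contain $B_h(\sim)$, and Corollary \ref{coset} applies.

Fix a flat family $\mathcal E$. For finite $F\subseteq K$, define
\[
\cl(F)=\{h\in K:\text{for no ${\sim}\in\mathcal E$ does $B_h(\sim)$ contain a
coset of $\langle F\rangle$}\}.
\]

\begin{Lem}\label{closure}
The following hold for finite $F,G\subseteq K$.
\begin{enumerate}
\item The set $\cl(F)$ is a $k$-subspace containing $F$, and $\cl(aF)=a\cl(F)$ for
all $a\in K^\times$.
\item If $G\subseteq\cl(F)$, then $\cl(G)\subseteq\cl(F)$.
\item There is $N\ge1$, depending only on $\mathcal E$, such that
$\cl(F)=\cl(F_0)$ for some $F_0\subseteq F$ with $|F_0|\le N$.
\item For each $n$, the relation $h\in\cl(\{f_1,\dots,f_n\})$ is a countable union
of definable subsets of $K^{n+1}$.
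\end{enumerate}
\end{Lem}

\begin{proof}
(1) By Corollary \ref{coset}, we have $h\in\cl(F)$ if and only if no $B_h(\sim)$
belongs to a complete $\langle F\rangle$-periodic type. Translates of such types
are again $\langle F\rangle$-periodic, and
\[
B_{h+h'}(\sim)\subseteq B_h(\sim)\cup(B_{h'}(\sim)-h).
\]
So $\cl(F)$ is closed under addition. It contains $0$, and it contains $F$ by
flatness. The invariance of $\mathcal E$ gives $\cl(aF)=a\cl(F)$. For
$a\in k^\times$ we have $\langle aF\rangle=\langle F\rangle$, so $\cl(F)$ is a
$k$-subspace.

(2) Let $G\subseteq\cl(F)$ and $h\notin\cl(F)$. Choose ${\sim}\in\mathcal E$ and a
complete $\langle F\rangle$-periodic type $p$ containing $B_h(\sim)$. For
$v\in\langle G\rangle$, the set $B_v(\sim)$ belongs neither to $p$ nor to $p+h$.
Realizing countably many formulas of $p$, we find $z\in K$ with
\begin{equation}\label{witness}
z+v\sim z\not\sim z+h\sim z+h+v\qquad\text{for all }v\in\langle G\rangle.
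\end{equation}
Then $z+\langle G\rangle\subseteq B_h(\sim)$, so $h\notin\cl(G)$.

(3) Let $F_0\subseteq F$ be minimal with $\cl(F_0)=\cl(F)$. By (2), no $h\in F_0$
lies in $\cl(F_0\setminus\{h\})$. For each $h\in F_0$, apply \eqref{witness} with
$F_0\setminus\{h\}$ in the role of both $F$ and $G$. This gives
${\sim_h}\in\mathcal E$ and $z_h\in K$ such that, for all $S\subseteq F_0$,
\[
z_h+\sum_{f\in S}f\ \sim_h\ z_h\quad\Longleftrightarrow\quad h\notin S.
\]
Since $\mathcal E$ is uniformly definable, NIP bounds $|F_0|$.

(4) By saturation, $h\notin\cl(\{f_1,\dots,f_n\})$ if and only if for each finite
$S\subseteq k^n$ there are ${\sim}\in\mathcal E$ and $z$ with
$z+s\cdot f\in B_h(\sim)$ for all $s\in S$.
\end{proof}

For infinite $A\subseteq K$, let $\cl(A)$ be the union of the closures of its
finite subsets. Properties (1) and (2) then hold for arbitrary sets. For finite
non-empty $F\subseteq K^\times$, put
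\[
E(F)=\{x\in K:xF\subseteq\cl(F)\}=\{x\in K:x\cl(F)\subseteq\cl(F)\}.
\]
This is a $k$-subalgebra of $K$, and $E(F)\subseteq E(FG)$. Hence these algebras
form a directed family, and their union
\[
R_{\mathcal E}=\bigcup_FE(F)
\]
is a ring. Together with Lemma \ref{closure}(3), directedness gives the following.

\begin{Lem}\label{module}
For every finite $H\subseteq R_{\mathcal E}$ there is $f\in(K^\times)^N$ such that
$W=\cl(\{f_1,\dots,f_N\})$ satisfies $HW\subseteq W$. \qed
\end{Lem}

We recall the weak approximation theorem (\cite[Lemma 3.2.6 and Theorem
3.2.7]{EP05}). Let $A_1,\dots,A_r$ be pairwise incomparable valuation rings of a
field, with maximal ideals $\mm_i$ and intersection $R$. Then the ideals
$R\cap\mm_i$ are distinct, they are exactly the maximal ideals of $R$, and $A_i$
is the localization of $R$ at $R\cap\mm_i$. In particular, there is $e\in R$ which
lies in $\mm_1$ and in no other $\mm_i$, and then
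\begin{equation}\label{local}
x\in A_1\quad\Longleftrightarrow\quad
\exists s\in R\ \,(sx\in R\ \wedge\ 1\in sR+eR).
\end{equation}

\begin{Prop}\label{val}
There are non-trivial valuation rings $A_1,\dots,A_r$ of $K$, containing $k$, with
$R_{\mathcal E}=A_1\cap\dots\cap A_r$. Here $r=0$ means that $R_{\mathcal E}=K$.
Each $A_i$ induces a definable V-topology and has a non-trivial externally
definable coarsening.
\end{Prop}

\begin{proof}
Write $R=R_{\mathcal E}$. Call a valuation ring $A$ \emph{closed} if $\cl(A)=A$;
such a ring contains $k$. If $A$ is closed and $f$ is an element of least value in
a finite non-empty set $F\subseteq K^\times$, then
\begin{equation}\label{least}
\cl(F)\subseteq\cl(fA)=fA.
\end{equation}

\smallskip\noindent
\emph{Claim 1:} $R$ is the intersection of the closed valuation rings.

\smallskip
\emph{Proof of Claim 1:} This is Lorenzen's argument. By \eqref{least}, each
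$E(F)$ is contained in each closed valuation ring. Conversely, let $x\notin R$.
Consider the subrings $A\supseteq k$ for which there is no finite non-empty
$F\subseteq K^\times$ with $xF\subseteq\cl(AF)$. The ring $k$ is one of them, and
by Zorn's lemma there is a maximal one, say $A$. Taking $F=\{1\}$ shows that
$x\notin A$.

For $0\ne a\in A$ we have $a\cl(A)=\cl(aA)\subseteq\cl(A)$. So for
$0\ne b\in\cl(A)$ we have $bA\subseteq\cl(A)$, and hence
$b\cl(A)\subseteq\cl(A)$. Thus $\cl(A)$ is a ring. Also
$\cl(A)F\subseteq\cl(AF)$ for all $F$, so maximality gives $\cl(A)=A$.

Suppose that $y\in K^\times$ and $y,y^{-1}\notin A$. By maximality, there are
$F_1$ and $F_2$ with $xF_1\subseteq\cl(A[y]F_1)$ and
$xF_2\subseteq\cl(A[y^{-1}]F_2)$. For $F=F_1F_2$ and large $n$, we get
\[
xF\subseteq\cl\Big(\bigcup_{j=0}^nAy^jF\Big)\qquad\text{and}\qquad
xF\subseteq\cl\Big(\bigcup_{j=0}^nAy^{-j}F\Big).
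\]
Let $G=\bigcup_{|i|\le n}y^iF$. Multiply the first inclusion by $y^i$ for
$-n\le i\le0$, and the second by $y^i$ for $0\le i\le n$. This gives
$xG\subseteq\cl(AG)$, a contradiction. So $A$ is a closed valuation ring omitting
$x$.

\smallskip\noindent
\emph{Claim 2:} There are no $N+1$ pairwise incomparable closed valuation rings.

\smallskip
\emph{Proof of Claim 2:} Given such rings $A_0,\dots,A_N$, weak approximation
yields elements $e_0,\dots,e_N$ such that $e_i$ is a unit of $A_i$ and lies in the
maximal ideal of $A_j$ for $j\ne i$. By \eqref{least}, no $e_i$ is in the closure
of the others. This contradicts Lemma \ref{closure}(3).

\smallskip
The intersection of a chain of closed valuation rings is a closed valuation ring.
So each closed valuation ring contains a minimal one, and by the claims $R$ is the
intersection of the finitely many minimal ones, $A_1,\dots,A_r$. We may assume
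$R\ne K$, in which case they are all non-trivial.

By Lemma \ref{closure}(4), $R$ is a countable union of definable sets. By
\eqref{local}, so is $A_i$. For each $x\ne0$, one of $x$ and $x^{-1}$ lies in
$A_i$. By saturation, the same is true for some definable set $D$ with
$0\in D\subseteq A_i$. Then $\mm_i\subseteq D\subseteq A_i$, where $\mm_i$ is the
maximal ideal. Hence the sets $aD$, $a\ne0$, form a basis of neighbourhoods of $0$
for the topology of $A_i$.

Finally, take $0\ne\pi\in\mm_i$. The valuation ring $A_i[\pi^{-1}]$ is the union
of the increasing chain of uniformly definable sets $\pi^{-n}D$. It is therefore
externally definable, and it differs from $K$ by saturation.
\end{proof}

\section{A criterion for the existence of a definable V-topology}\label{sec3}

In this section, we apply Proposition \ref{val} to partitions of the field into
two definable sets. Note that having a definable V-topology is a property of the
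complete theory (\cite[Section 3]{HHJ20}).

\begin{Lem}\label{good}
Let $K$ be an infinite $\aleph_1$-saturated NIP field with no definable
V-topology. Let $\mathcal X$ be a non-empty uniformly definable family of subsets
of $K$ which is invariant under the affine group of $K$. Let
$H\subseteq K^\times$ be finite and let $\varepsilon>0$. Then there are
$z_1,\dots,z_m\in K$ and a map $\mu\colon\mathcal X\to\{0,1\}$, vanishing on
finite sets, such that
\[
\Big|\frac{\#\{i:z_i+h\in X\}}m-\mu(X)\Big|\le\varepsilon
\]
for all $X\in\mathcal X$ and all $h\in\{0\}\cup\{az_j:a\in H,\ j\le m\}$.
\end{Lem}

\begin{proof}
Fix a countably infinite subfield $k$. The partitions $\{X,K\setminus X\}$ for
$X\in\mathcal X$ form a flat family $\mathcal E$, and $R_{\mathcal E}=K$ by
Proposition \ref{val}. Let $N$ be as in Lemma \ref{closure}, and write
$\mathcal X=(X_c)_c$. Apply Lemma \ref{test} to the formula $x\cdot u\in X_c$,
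where $|x|=N$, the tuple $y$ is empty, and $(u,c)$ is the parameter. This gives
$d$, and then points $t_1,\dots,t_m\in K^N$ for some fixed $m>d/\varepsilon$.

By Lemma \ref{module}, there is $f\in(K^\times)^N$ such that
$W=\cl(\{f_1,\dots,f_N\})$ is closed under multiplication by $at_{ij}$ for every
$a\in H$ and every coordinate $t_{ij}$. Put $V=\langle f_1,\dots,f_N\rangle$ and
$z_i=t_i\cdot f$. Then $az_j\in W$ for all $a\in H$ and $j\le m$.

Set $\mu(X)=1$ if $X$ contains a coset $w+V$ with $w\in W$, and $\mu(X)=0$
otherwise. As $V$ is infinite, $\mu$ vanishes on finite sets. If $\mu(X)=1$, then
$X$ meets $w'+V$ for every $w'\in W$. Indeed, otherwise $w+V$ would be contained
in $X\mathbin{\triangle}(X-(w'-w))$, which is impossible as $w'-w\in W$.

We may assume that $1\in H$, so that $z_i\in W$. Let $X\in\mathcal X$ and
$h\in W$. Since $X-h\in\mathcal X$, for all but at most $d$ indices $i$ the coset
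$z_i+h+V$ is contained in $X$ or disjoint from $X$. By the previous paragraph, it
is contained in $X$ if $\mu(X)=1$ and disjoint from $X$ if $\mu(X)=0$.
\end{proof}

Recall that in an NIP theory a global type is \emph{generically stable} if it is
definable and finitely satisfiable in a small model. The Morley powers
$p^{\otimes n}$ of such a type are invariant under permutations of the variables
(\cite[Section 2.2]{Sim15}). A definable group is \emph{definably amenable} if its
definable subsets carry a left-invariant finitely additive probability measure.

\begin{Thm}\label{main1}
For an infinite NIP field $K$, the following are equivalent:
\begin{enumerate}
\item $K$ has no definable V-topology;
\item for every $n$, some generically stable global type on $\GL_n$ is fixed by
all left and right translations by elements of $\GL_n(K)$;
\item some generically stable global type on $\mathbb P^1$ is fixed by
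$\PGL_2(K)$;
\item $\SL_2(K)$ is definably amenable.
\end{enumerate}
\end{Thm}

\begin{proof}
(1)$\Rightarrow$(2). Let $K_1\succ K$ be $\aleph_1$-saturated. Consider the
triples $\nu=(\Delta,H,\varepsilon)$, where $\Delta$ is a finite non-empty set of
formulas $\psi(x;y)$ with $x$ a single field variable, $H\subseteq K^\times$ is
finite, and $\varepsilon>0$. They form a directed set, in which $\Delta$ and $H$
grow and $\varepsilon$ shrinks. Let $\mathcal D$ be an ultrafilter containing all
its upward cones. For each $\nu$, apply Lemma \ref{good} in $K_1$ to the affine
images of instances of formulas in $\Delta$. We obtain points
$z^\nu_1,\dots,z^\nu_{m_\nu}$.

Let $M$ be the ultrapower of $K_1$ by $\mathcal D$, and let $\monster\succ M$ be a
monster model. A definable subset $X$ of the field $M$ is an ultraproduct of
instances $X_\nu$ of a single formula. Put
\[
\fr(X)=\lim_{\nu\to\mathcal D}\frac{\#\{i:z_i^\nu\in X_\nu\}}{m_\nu}.
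\]
This is a finitely additive probability measure. By Lemma \ref{good}, it takes
only the values $0$ and $1$, and it vanishes on points. So it is a non-realized
complete type over $M$.

\smallskip\noindent
\emph{Claim 1:} This type has a generically stable global extension $p$ which is
definable over $M$.

\smallskip
\emph{Proof of Claim 1:} Fix $\psi(x;y)$. By the VC-theorem (\cite[Chapter
6]{Sim15}), there is $r$ such that for each $\nu$ some $r$ of the points
$z_i^\nu$, with repetitions allowed, give the frequency of every instance of
$\psi$ up to an error of $1/4$. We get $b_1,\dots,b_r\in M$ such that
$\psi(x;c)$ is in the type if and only if most of the $b_j$ satisfy it. So the
type is definable. Its definable global extension is given by the same majority
votes, and hence is finitely satisfiable in $M$.

\smallskip
Let $S_\psi$ be the set of $h$ such that, for all $c$, we have
$\psi(x+h;c)\in p$ if and only if $\psi(x;c)\in p$. It is definable over $M$.

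\smallskip\noindent
\emph{Claim 2:} For all $\psi$ and all $a\in K^\times$, the type $p$ contains the
formula $ax\in S_\psi$.

\smallskip
\emph{Proof of Claim 2:} Choose an index $j(\nu)\le m_\nu$ for each $\nu$, and let
$h\in M$ be the class of $(az^\nu_{j(\nu)})_\nu$. By Lemma \ref{good},
$\fr(X-h)=\fr(X)$ for all $X$, so $h\in S_\psi$. Write $S_\psi(M)$ as an
ultraproduct of sets $S_\nu$. Since the indices $j(\nu)$ were arbitrary, for
$\mathcal D$-almost all $\nu$ we have $az^\nu_j\in S_\nu$ for every $j$. Thus
$\fr(a^{-1}S_\psi)=1$.

\smallskip
Let $z_2$ realize $p$, let $z_1$ realize the definable extension of $p$ to
$\monster z_2$, and let $a\in K^\times$. By Claim 2, $az_2$ lies in every
$S_\psi$, so $z_1+az_2$ has the same type as $z_1$ over $\monster z_2$. By
symmetry, $p^{\otimes n}$ is fixed by all elementary matrices over $K$, and hence
by $\SL_n(K)$. Applying this to the diagonal matrix with entries $a$ and $a^{-1}$
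gives $ap=p$. So $p^{\otimes n}$ is fixed by $\GL_n(K)$.

Now view $p^{\otimes n^2}$ as a type of $n\times n$ matrices. It is generically
stable. It concentrates on $\GL_n$, because $p$ is not realized and so the entries
are algebraically independent. It is the Morley product of the types of the
columns, and also of the types of the rows. Hence it is fixed by left and right
translations.

(2)$\Rightarrow$(3) and (2)$\Rightarrow$(4). Take $n=2$ and push the type forward
along $g\mapsto g\infty$, respectively along
$g\mapsto g\operatorname{diag}(1,\det g^{-1})$.

(3)$\Rightarrow$(1) and (4)$\Rightarrow$(1). In both cases, the definable subsets
of $\mathbb P^1(K)$ carry an $\SL_2(K)$-invariant finitely additive probability
measure. Suppose that $U_0$ is a definable bounded neighbourhood of $0$ in a
V-topology. Then $U=U_0\cup\{-1/x:x\in K\setminus U_0\}$ is definable and bounded.
The set $U$ and its image under $x\mapsto-1/x$ cover $\mathbb P^1(K)$, so $U$ has
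measure at least $1/2$. But a bounded set has three pairwise disjoint additive
translates, a contradiction.
\end{proof}

\begin{Cor}\label{distal}
An infinite NIP field $K$ has a definable V-topology in each of the following
cases:
\begin{enumerate}
\item the ambient structure is distal;
\item some linear order on the set $K$ is definable.
\end{enumerate}
\end{Cor}

\begin{proof}
In both cases, every generically stable type $p$ on $K$ is realized. For (1), see
\cite[Chapter 9]{Sim15}. For (2), the type $p^{\otimes2}(x,y)$ is symmetric, so it
contains neither $x<y$ nor $y<x$. Thus condition (3) of Theorem \ref{main1} fails.
\end{proof}

\section{NIP fields and Hilbertianity}\label{sec4}

Up to and including Proposition \ref{two}, $K$ is an infinite $\aleph_1$-saturated
NIP field, and $k$ denotes a countably infinite subfield.

\begin{Def}
A definable subgroup $T\le K^\times$ is \emph{flat} over $k$ if the equivalence
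relation $xT=yT$ on $K$ is flat over $k$.
\end{Def}

For this relation we have $B_h=hB_1$ whenever $h\ne0$. So, by Corollary
\ref{coset}, $T$ is flat if and only if every complete $k$-periodic type over $K$
contains the formula $(x+1)/x\in T$. In that case, each such type contains
$(x+a)/x\in T$ for all $a\in k$. Flatness is preserved when $k$ is enlarged.

\begin{Thm}\label{open}
Let $T\le K^\times$ be flat over $k$. Then $T$ is open in the topology generated
by finitely many non-trivial valuations, each of which induces a definable
V-topology. If $T\ne K^\times$, then $K$ has a non-trivial externally definable
valuation which is trivial on $k$.
\end{Thm}

\begin{proof}
Write $x\sim y$ for $xT=yT$. This single relation forms a flat family
$\mathcal E$. Let $R=R_{\mathcal E}=A_1\cap\dots\cap A_r$ be as in Proposition
\ref{val}, and let $N$ be as in Lemma \ref{closure}. Apply Lemma \ref{test} to the
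formula
\[
(x+y)\cdot u\sim x\cdot u,\qquad |x|=|y|=|u|=2N,
\]
whose parameters are $u$ and the parameters defining $T$. Taking $m=d+1$, we get
$t_1,\dots,t_m\in K^{2N}$. Let $U$ be the set of $a\in K^\times$ such that
\[
(a-1)t_{ij}\in R\quad\text{and}\quad(1-a^{-1})t_{ij}\in R
\qquad\text{for all }i,j.
\]
This is a neighbourhood of $1$ in the topology generated by $A_1,\dots,A_r$, and
it equals $K^\times$ if $r=0$. So both assertions follow from Proposition
\ref{val} once we show that $U\subseteq T$.

Let $a\in U$. By Lemma \ref{module}, there is $f\in(K^\times)^N$ such that
$W=\cl(\{f_1,\dots,f_N\})$ is closed under multiplication by all $(a-1)t_{ij}$ and
all $(1-a^{-1})t_{ij}$. Put
\[
u=(f,a^{-1}f),\qquad V=\langle f_1,\dots,f_N\rangle,\qquad
V'=V+a^{-1}V=\{s\cdot u:s\in k^{2N}\}.
\]
Choose an index $i$ for which the conclusion of Lemma \ref{test} holds with
parameter $u$, and let $z=t_i\cdot u$. Then for each $v\in V'$, the coset $z+V'$
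is contained in $B_v(\sim)$ or disjoint from it. Flatness excludes the first
possibility. Hence
\begin{equation}\label{constant}
z+v\sim z\qquad\text{for all }v\in V'.
\end{equation}
In particular $z\ne0$, since the class of $0$ is $\{0\}$. Next,
\[
h:=az-z=\sum_{j=1}^N(a-1)t_{ij}f_j+\sum_{j=1}^N(1-a^{-1})t_{i,N+j}f_j
\]
lies in $W$. So $B_h(\sim)$ does not contain $z+V$, and there is $v\in V$ with
$z+v+h\sim z+v$. Using \eqref{constant} at both ends, we obtain
\[
az\sim a(z+a^{-1}v)=z+v+h\sim z+v\sim z.
\]
Thus $a\in T$.
\end{proof}

For the group of $\ell$th powers, any failure of Hilbertianity implies flatness.
The following lemma may be compared with \cite[Proposition 2.4]{CFTY26}, where the
translates of a generic element of a stable field are shown to lie in distinct
cosets.

\begin{Lem}\label{flat}
Let $\operatorname{char}(K)=0$ and let $\ell$ be a prime. Suppose that there are
distinct $a_1,\dots,a_n\in k$ such that for no $t\in K$ are $t+a_1,\dots,t+a_n$
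independent modulo $\ell$th powers. Then $T=(K^\times)^\ell$ is flat over $k$.
\end{Lem}

\begin{proof}
Let $t\in K$ have $k$-periodic type over $k$; in particular $t\notin k$. As $T$ is
$\emptyset$-definable, it suffices to show that $(t+1)/t\in T$. Let
$\Lambda=\mathbb F_\ell[k]$ be the group ring of the additive group of $k$, with
basis $([a])_{a\in k}$ and identity $[0]$. It is a domain, since $k$ is
torsion-free. By periodicity,
\[
I=\Big\{\sum_ae_a[a]\in\Lambda:\ \prod_a(t+a)^{e_a}\in T\Big\}
\]
is an ideal. For $\lambda\in k^\times$, let $\sigma_\lambda$ be the automorphism
$[a]\mapsto[\lambda a]$ of $\Lambda$.

Given $\lambda\in k^\times$, the hypothesis yields $0\ne e\in\mathbb F_\ell^n$
with $\prod_i(t/\lambda+a_i)^{e_i}\in T$. The same relation holds with $t+\lambda$
in place of $t$. Dividing the two, we see that $I$ contains the image of
$([1]-[0])\sum_ie_i[a_i]$ under $\sigma_\lambda$. So the non-zero element
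\[
g=\sum_ag_a[a]:=([1]-[0])\prod_{0\ne e\in\mathbb F_\ell^n}\ \sum_ie_i[a_i]
\]
satisfies $\sigma_\lambda(g)\in I$ for all $\lambda\in k^\times$. Let
$I_0\subseteq I$ be the ideal generated by these elements. It is invariant under
every $\sigma_\lambda$.

Let $P\supseteq I_0$ be a prime ideal, and let $\chi(a)$ be the image of $[a]$ in
the fraction field of $\Lambda/P$. Then $\sum_ag_a\chi(\lambda a)=0$ for all
$\lambda\in k$; for $\lambda=0$ this holds because $\sum_ag_a=0$. By the linear
independence of characters, there are $a\ne a'$ such that the characters
$\lambda\mapsto\chi(\lambda a)$ and $\lambda\mapsto\chi(\lambda a')$ agree. Hence
$\chi$ is trivial, and $[1]-[0]\in P$.

So $[1]-[0]$ lies in the radical of $I_0$, and
$[\ell^j]-[0]=([1]-[0])^{\ell^j}\in I_0$ for some $j$. Applying
$\sigma_{\ell^{-j}}$ gives $[1]-[0]\in I$, as required.
\end{proof}

\begin{Prop}\label{two}
Suppose that $K$ has characteristic $0$, contains a primitive $\ell$th root of
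unity $\zeta$, and carries two independent non-trivial definable valuations $v_1$
and $v_2$. Then $K$ is $\ell$-Hilbertian.
\end{Prop}

\begin{proof}
Suppose not. By Lemma \ref{flat}, $(K^\times)^\ell$ is flat over some $k$. Enlarge
$k$ so that it contains elements $\lambda_1,\lambda_2$ with
$v_i(\lambda_i)<-\ell v_i(\ell)$.

Let $U_i=\{x:v_i(x-1)>v_i(\ell)\}$. This group contains no non-trivial $\ell$th
root of unity, because $\prod_{j=1}^{\ell-1}(1-\zeta^j)=\ell$. Let $T'$ be the
group of those $x$ which have an $\ell$th root $u_1(x)\in U_1$ and an $\ell$th
root $u_2(x)\in U_2$. These roots are unique, so $\theta(x)=u_1(x)/u_2(x)$ is a
definable homomorphism from $T'$ to the group of $\ell$th roots of unity. Let $T$
be its kernel.

\smallskip\noindent
\emph{Claim:} $T$ is flat over $k$.

\smallskip
\emph{Proof of Claim:} Let $t$ realize a complete $k$-periodic type over $K$ in an
elementary extension. If $v_i(t)>v_i(\lambda_i)$, then
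$v_i(t+\lambda_i)=v_i(\lambda_i)$, contrary to periodicity. So
$v_i(1/t)>\ell v_i(\ell)$. By flatness of the $\ell$th powers, we can write
$1+1/t=y^\ell$. As $\prod_j(y-\zeta^j)=1/t$, for each $i$ some $y\zeta^{-j}$ lies
in $U_i$. Hence $1+1/t\in T'$, which shows that $T'$ is flat.

Consequently $a\mapsto\theta((t+a)/t)$ is defined on all of $k$. It is a
homomorphism, since
\[
\frac{t+a+b}t=\frac{(t+b)+a}{t+b}\cdot\frac{t+b}t
\]
and $t+b$ has the same type as $t$ over $K$. As $k$ is divisible, this
homomorphism is trivial. So $(t+1)/t\in T$, and the claim follows.

\smallskip
By Theorem \ref{open}, $T$ is open in the topology generated by finitely many
valuations. We may add $v_1$ and $v_2$ to them, and discard valuations which
repeat a topology. The remaining ones are pairwise independent. By the
approximation theorem (\cite[Theorem 2.4.1]{EP05}), there is $y\in K$ as close as
we like to $\zeta$ with respect to $v_2$, and to $1$ with respect to all the
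others. Then $y^\ell\in T$, $y\in U_1$ and $y\zeta^{-1}\in U_2$. But this gives
$\theta(y^\ell)=\zeta$, a contradiction.
\end{proof}

From now on, $K$ need not be saturated. Proposition \ref{two} remains true, since
its hypotheses pass to elementary extensions and being $\ell$-Hilbertian is an
elementary property.

\begin{Thm}\label{hens}
Let $(K,v)$ be an NIP valued field which is not henselian, and let $\ell$ be a
prime. Then there are a finite extension $L/K$ and a definable valuation $w$ on
$L$, coarsening a prolongation of $v$ and possibly trivial, such that $Lw$ is an
$\ell$-Hilbertian field of characteristic $0$. In particular,
$L^\times/(L^\times)^\ell$ is infinite.
\end{Thm}

\begin{proof}
By Fact \ref{known}, $\operatorname{char}(K)=0$. Choose a finite extension $L/K$
which contains the $\ell$th roots of unity and to which $v$ has at least two
prolongations. The integral closure of $\OO_v$ in $L$ is definable, since it
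consists of the elements whose characteristic polynomial has coefficients in
$\OO_v$. It is the intersection of the valuation rings of the finitely many
prolongations, which are pairwise incomparable (\cite[Sections 3.1 and
3.2]{EP05}). By \eqref{local}, each of these rings is definable.

Let $\OO_1$ and $\OO_2$ be two of them. The definable set of products
$\OO_1\OO_2$ is closed under multiplication. It is also closed under addition,
because it is closed under multiplication by the valuation ring $\OO_1$. So it is
the ring of the finest common coarsening $w$. On $Lw$, the rings $\OO_1$ and
$\OO_2$ induce two independent non-trivial definable valuations. By Fact
\ref{known}, $Lw$ has characteristic $0$. So it contains a primitive $\ell$th root
of unity, and it is $\ell$-Hilbertian by Proposition \ref{two}.

For the last assertion, note that units whose residues are independent modulo
$\ell$th powers are themselves independent modulo $\ell$th powers.
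\end{proof}

We are ready to prove the second dichotomy.

\begin{Thm}\label{main2}
An NIP field $K$ of characteristic $0$ is elementarily equivalent, as a ring, to a
field with a non-trivial henselian valuation if and only if it is not virtually
Kummer--Hilbertian.
\end{Thm}

\begin{proof}
For fixed $\ell$, $d$ and $n$, the condition in the definition of a virtually
Kummer--Hilbertian field is expressed by a sentence of the language of rings. So
both properties depend only on the theory of the field $K$.

Suppose that $v$ is a non-trivial henselian valuation on $K$. Given $\ell$, choose
$\delta\in K^\times$ with $v(\delta)>2v(\ell)$. Let $t$ lie in a finite extension
$L$, with $t\ne0,-1$. One of $v(t)$ and $v(t+1)$ is at most $0$. By Hensel's
lemma, one of
\[
\frac{t+\delta}t\qquad\text{and}\qquad\frac{t+1+\delta}{t+1}
\]
is an $\ell$th power in $L$. So the four elements $0,\delta,1,1+\delta$ show that
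the defining condition fails for $\ell$ and every $d$.

Conversely, suppose that $K$ is not virtually Kummer--Hilbertian. We may assume
that $K$ is $\aleph_1$-saturated. For each pair $(\ell,d)$, choose a finite tuple
$a^{\ell,d}$ of distinct elements of $K$ for which the defining condition fails.
Let $k$ be the subfield generated by all these tuples.

If $K$ is algebraically closed, then every valuation on $K$ is henselian and we
are done. Otherwise, by Kummer theory, there are a finite extension $K'/K$ and a
prime $\ell$ with $(K'^\times)^\ell\ne K'^\times$ (see \cite[Lemma 2.3]{CFTY26}).
The field $K'$ is definable in $K$, so it is an $\aleph_1$-saturated NIP field. By
Lemma \ref{flat}, the group $(K'^\times)^\ell$ is flat over $k$. By Theorem
\ref{open}, $K'$ has a non-trivial externally definable valuation which is trivial
on $k$. Its restriction $v$ to $K$ is non-trivial, as $K'/K$ is algebraic. By
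Shelah's theorem on externally definable sets (\cite[Corollary 3.24]{Sim15}),
$(K,v)$ is NIP.

Assume that $v$ is not henselian, and let $L$ and $w$ be given by Theorem
\ref{hens} for the prime $2$. Write $(a_1,\dots,a_n)=a^{2,[L:K]}$. As $w$ is
trivial on $k$, the $a_i$ have distinct residues. Since $Lw$ is $2$-Hilbertian,
there is $t\in\OO_w$ such that the residues of the $t+a_i$ are independent modulo
squares. Then the $t+a_i$ are independent modulo squares in $L$, against the
choice of the $a_i$. So $v$ is henselian.
\end{proof}

We close by recording what is left of Shelah's conjecture in characteristic $0$.

\begin{Cor}\label{equiv}
The following are equivalent:
\begin{enumerate}
\item every NIP field of characteristic $0$ is algebraically closed, is real
closed, or has a non-trivial henselian valuation;
\item for every prime $\ell$, every $\ell$-Hilbertian field of characteristic $0$
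has the independence property.
\end{enumerate}
\end{Cor}

\begin{proof}
Each field listed in (1) is elementarily equivalent to one with a non-trivial
henselian valuation. So (1) implies (2) by Theorem \ref{main2}.

Assume (2). By Theorem \ref{hens}, every NIP valued field is henselian. Let $K$ be
an NIP field of characteristic $0$ which is neither algebraically closed nor real
closed, and let $K_1\succ K$ be $\aleph_1$-saturated. Some finite extension $K'$
of $K_1$ satisfies $(K'^\times)^\ell\ne K'^\times$ for some $\ell$, and $K'$ is
not $\ell$-Hilbertian. By Lemma \ref{flat} and Theorem \ref{open}, $K_1$ has a
non-trivial externally definable valuation, which must be henselian.

By \cite[Theorem 5.2]{JK15}, a field which is elementarily equivalent to a field
with a non-trivial henselian valuation, and which is neither separably closed nor
real closed, has a non-trivial definable valuation. If $v$ is such a valuation on
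$K$, then $(K,v)$ is NIP, and so $v$ is henselian.
\end{proof}

\end{document}
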